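\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\FF}{\mathcal F}
\newcommand{\KK}{\mathcal K}
\newcommand{\DD}{\mathcal D}
\newcommand{\RR}{\mathcal R}
\newcommand{\Aa}{\mathcal A}
\newcommand{\MM}{\mathfrak M}
\newcommand{\NN}{\mathfrak N}
\newcommand{\hh}{\mathfrak h}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Thermalization of a Free Particle in the Massless Nelson Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a quantum particle in $\R^3$, coupled to a massless scalar Bose field at positive temperature, approaches thermal equilibrium. This holds for every nonzero coupling constant and every temperature. The particle is not confined and its velocity is not bounded. Its momentum distribution converges to an explicit limit, its position spreads, and its mean velocity tends to zero. The proof rests on a propagation estimate at the light cone, from which we deduce that the incoming and outgoing fields exist and generate all observables.
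\end{abstract}

\section{Introduction and Results}

Our subject is the translation invariant massless Nelson model in three dimensions \cite{Ne}. A free particle with position $x$ and momentum $p=-i\nabla_x$ is coupled linearly to a scalar Bose field,
\[
H_\lambda=\tfrac12p^2+\int|k|a^*(k)a(k)\,dk+\lambda\int v(k)\big(e^{ik\cdot x}a(k)+e^{-ik\cdot x}a^*(k)\big)dk,
\qquad v=\frac{\widehat\rho}{\sqrt{2|k|}} .
\]
At zero temperature the motion of the particle is governed by the minimal energy $E_\lambda(P)$ at total momentum $P$. Abdesselam and Hasler \cite{AH} proved that this function is analytic and strictly convex for small $\lambda$ and $P$, and they found a convergent expansion for the effective mass. A dressed particle on this mass shell keeps its velocity $\nabla E_\lambda(P)$ forever; see \cite{Fr,Pi,HHS} for the construction of such states.

This paper is about what becomes of the particle when the field has positive temperature. One expects that collisions with thermal bosons erase the memory of the initial velocity, however weak the coupling, and that no sharp dispersion law survives \cite{NRT}. The effect is invisible to the usual golden rule, because a slow particle can neither emit nor absorb a single boson.

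For confined quantum systems, return to equilibrium is known at small coupling under a golden rule condition \cite{JP1,BFS,DJ,FM}. Confined classical systems were treated at arbitrary coupling in \cite{JP2}. For a mobile particle, Erd\H{o}s \cite{Er} derived a Boltzmann equation in the weak coupling limit. At fixed small coupling, thermalization and diffusion were proved for a lattice particle with one reservoir at each site \cite{DFP}. The closest results to ours are those of De Roeck and Fr\"ohlich \cite{DF} and De Roeck and Kupiainen \cite{DK}, who prove thermalization and diffusion in an extended field. They need small $\lambda$ and a lattice particle with an internal degree of freedom and a mass of order $\lambda^{-2}$. For a linear dispersion relation they also need dimension at least four. The introduction of \cite{DK} names the large mass and the $1/t$ decay of three dimensional waves as the remaining obstacles.

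We prove thermalization for $H_\lambda$ itself, with none of these restrictions. The limiting momentum distribution turns out to be the functional integral from which $E_\lambda(P)$ is extracted in \cite{AH}, with the field covariance made periodic in time. We do not obtain a rate of convergence, and we do not prove that the motion is diffusive.

The proof has three steps. The first is specific to massless scalar bosons in three dimensions. A wave decays only like $1/t$ on the light cone, and nothing prevents a non-relativistic particle from travelling with the wave front. We show that the time spent there, weighted by $1/t$, has finite expectation. This occupation time is essentially the Li\'enard--Wiechert potential of the trajectory. We bound it by comparing the quantum particle with the best classical path through the thermal noise, in the spirit of greedy lattice animals \cite{CGGK}. The resulting estimate is used as in Kato's theory of smooth operators \cite{Ka}.

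In the second step we regard incoming waves as controls. Rapidly oscillating waves act on the particle through a ponderomotive potential, and two iterations of this effect produce arbitrary potentials. The idea of enlarging a set of controls by fast oscillations comes from geometric control theory \cite{AS}.

The third step is an operator algebraic form of Hopf's argument, in which the outgoing and incoming fields replace the stable and unstable foliations. Its use with weak limits, which gives mixing, follows Babillot \cite{Ba} and Coud\`ene \cite{Co}.

We now define the model at positive temperature and state the results. Throughout, $\widehat\rho$ is a radial Schwartz function with $\widehat\rho>0$, $\lambda\neq0$ is real, and $0<\beta<\infty$. Constants $c,C$ may depend on these data. We write $\la y\ra=(1+|y|^2)^{1/2}$.

Let $\hh=\{f\in L^2(\R^3):|k|^{-1/2}f\in L^2\}$, so that $v\in\hh$, and put
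\[
f^y=e^{-ik\cdot y}f,\qquad f_t=e^{-it|k|}f,\qquad n(k)=(e^{\beta|k|}-1)^{-1}.
\]
We use the Araki--Woods representation \cite{AW}. Let $\FF$ be the Fock space over $L^2\oplus L^2$, with vacuum $\Omega$ and number operator $N$. For $f\in\hh$ let
\[
\iota f=\sqrt{1+n}\,f\oplus\sqrt n\,\bar f,\qquad \iota'f=\sqrt n\,f\oplus\sqrt{1+n}\,\bar f,
\]
\[
\phi(f)=a^*(\iota f)+a(\iota f),\qquad \phi'(f)=a^*(\iota'f)+a(\iota'f),\qquad W(f)=e^{i\phi(f)} .
\]
The operators $W(f)$ generate a factor $\RR$, whose commutant $\RR'$ is generated by the $e^{i\phi'(f)}$. Set $L_f=d\Gamma(|k|\oplus-|k|)$ and $P_f=d\Gamma(k\oplus-k)$. On $\KK=L^2(\R^3)\otimes\FF$ we define
\[
L=\tfrac12p^2+L_f+\lambda\phi(v^x),\qquad P=p+P_f,\qquad \MM=\mathcal B(L^2(\R^3))\,\bar\otimes\,\RR .
\]
The dynamics $\tau_t(A)=e^{itL}Ae^{-itL}$ preserves the factor $\MM$, and $L$ commutes with the translations $e^{iy\cdot P}$. For $q\in\R^3$ let
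\[
\NN_q=\{A\in\MM:\ e^{iy\cdot P}Ae^{-iy\cdot P}=e^{iq\cdot y}A\text{ for all }y\},\qquad \NN=\NN_0 .
\]
Thus $\NN_q=e^{iq\cdot x}\NN$. The algebra $\NN$ consists of the translation invariant observables, such as functions of $p$ and of the field seen from the particle.

A normal state is given by a density matrix on $\KK$. For example, the particle may have any wave function while the field is thermal. Finally, for a Brownian motion $b$ starting at $0$, let
\begin{gather*}
Z_\beta(P)=\E\exp\Big(iP\cdot b_\beta+\frac{\lambda^2}2\int_0^\beta\!\!\int_0^\beta C_\beta(b_s-b_r,s-r)\,ds\,dr\Big),\\
C_\beta(y,s)=\int v^2e^{ik\cdot y}\big[(1+n)e^{-|k||s|}+ne^{|k||s|}\big]dk .
\end{gather*}

\begin{theorem}\label{main}
There is a $\beta$-KMS state $\omega_\beta$ on $\NN$ such that the following hold for every normal state $\eta$, as $t\to\pm\infty$.
\begin{itemize}
\item[(a)] $\eta(\tau_t(A))\to\omega_\beta(A)$ for all $A\in\NN$. In particular, for every Borel set $B$,
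\[
\eta\big(\tau_t(1\{p\in B\})\big)\to\int_BZ_\beta(P)\,dP\Big/\int_{\R^3}Z_\beta(P)\,dP .
\]
\item[(b)] $\eta(\tau_t(A))\to0$ for all $A\in\NN_q$ with $q\ne0$. In particular, for every $R<\infty$,
\[
\sup_y\eta\big(\tau_t(1\{|x-y|\le R\})\big)\to0 .
\]
\item[(c)] $\eta\big(\tau_t(1\{|x|\ge\epsilon|t|\})\big)\to0$ for every $\epsilon>0$.
\end{itemize}
\end{theorem}

\begin{proof}
The state $\omega_\beta$ is constructed in Section \ref{standard}, and its momentum distribution is computed in Proposition \ref{FK}. The first assertions of (a) and (b) are Proposition \ref{mixing}, and (c) follows from Proposition \ref{drude}. For the second assertion of (b), choose a Schwartz function $g\ge1\{|x|\le R\}$. The supremum is at most $C\int|\widehat g(q)|\,|\eta(\tau_t(e^{iq\cdot x}))|\,dq$, which tends to zero by dominated convergence.
\end{proof}

\begin{remark}
By (b), the dynamic structure factor, i.e., the Fourier transform in time of $\omega_\beta(e^{-iq\cdot x}\tau_t(e^{iq\cdot x}))$, has no atoms for $q\neq0$. So the mass shell disappears at every positive temperature. The condition $\widehat\rho>0$ covers, for instance, Gaussian charge distributions. We use it to produce waves of arbitrarily high frequency, and our proof does not apply to a sharp ultraviolet cutoff.
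\end{remark}

The second result is the scattering theoretic statement behind Theorem \ref{main}. Put $W_t(f)=\tau_t(W(f_t))$.

\begin{theorem}\label{gen}
For $f\in C_c^\infty(\R^3\setminus\{0\})$ the strong limits $W_\pm(f)=\lim_{t\to\pm\infty}W_t(f)$ exist and are unitary. The von Neumann algebra $\Aa$ generated by all $W_+(f)$ and $W_-(f)$ is equal to $\MM$.
\end{theorem}

Theorem \ref{gen} is proved in Section \ref{asymptotic}, using the estimate of Section \ref{cone}.

\section{The Standard Representation}\label{standard}

In this section we construct $\omega_\beta$ and derive a symmetry which exchanges the two ends of a trajectory. The routine proofs of Lemmas \ref{dyn} and \ref{modular} are given in the Appendix.

Let $\DD$ be the space of vectors for which all the norms
\[
\|\Xi\|_m=\big\|\big(1+p^2+d\Gamma(|k|\oplus|k|)\big)^me^{mN}\Xi\big\|
\]
are finite. By a \emph{potential} we mean a real function $V\in C^\infty(\R^3\times\R)$ which is bounded together with all its derivatives. If $f\in\hh$ has compact support, then
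\begin{equation}\label{wave}
F_f(x,t)=-2\lambda\,\mathrm{Im}\int v(k)f(k)e^{i(k\cdot x-|k|t)}dk
\end{equation}
is a potential which solves the wave equation.

\begin{lemma}\label{dyn}
The operators $L$, $L-\frac12P^2$ and $L-\frac12P^2-\lambda\phi'(v)$ are essentially self-adjoint on $\DD$. For a potential $V$, the propagator $U_V(t,s)$ of $L+V(x,t)$ preserves $\DD$, and $t\mapsto U_V(t,s)\Xi$ is smooth in each norm $\|\cdot\|_m$ when $\Xi\in\DD$. For compactly supported $f\in\hh$,
\begin{equation}\label{shift}
W(f_t)^*U_V(t,s)W(f_s)=U_{V+F_f}(t,s).
\end{equation}
\end{lemma}

With $U=U_V(t,s)$, it follows that
\begin{equation}\label{heis}
\frac d{dt}\,U^*\Theta(\phi(f_t))U=U^*F_f(x,t)\,\Theta'(\phi(f_t))U .
\end{equation}
For $\Theta(r)=e^{i\sigma r}$ this is a consequence of \eqref{shift}. By Fourier transformation it holds strongly whenever $\Theta'\in C_c^\infty$. For $\Theta(r)=r$ it holds between vectors of $\DD$.

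Let $S_V(t,s)=e^{itL}U_V(t,s)e^{-isL}$. This is the time ordered exponential of $-i\tau_r(V(x,r))$, so it belongs to $\MM$. We write $S_V$ for the strong limit of $S_V(T,-T)$ as $T\to\infty$, if it exists. By \eqref{shift},
\begin{equation}\label{SW}
S_{F_f}(t,s)=W_t(f)^*W_s(f).
\end{equation}

Let $J_f$ be the second quantization of $g_1\oplus g_2\mapsto\bar g_2\oplus\bar g_1$. The formula $(J\Xi)(x)=e^{-ix\cdot P_f}J_f\Xi(-x)$ defines a conjugation on $\KK$. Direct computation gives
\begin{gather}\label{J}
JxJ=-x,\qquad JpJ=P,\qquad JL_fJ=-L_f,\\
J\phi(f^x)J=\phi'(f),\qquad J\phi(f)J=\phi'(f^x).\nonumber
\end{gather}
Let $\Psi^{\rm fr}=c\,e^{-x^2/\beta}\otimes\Omega$ be normalized, and put $K_0=\frac12p^2-\frac12P^2+L_f$.

\begin{lemma}\label{modular}
The algebra $\NN$ is generated by the operators $e^{iy\cdot p}$ and $W(f^x)$, and $\NN'$ is generated by $\RR'$ and the $e^{iy\cdot P}$. The vector $\Psi^{\rm fr}$ is cyclic and separating for $\NN$, with modular conjugation $J$ and modular operator $e^{-\beta K_0}$.
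\end{lemma}

We use the following result of Derezi\'nski, Jak\v si\'c and Pillet \cite[Sections 3 and 5]{DJP}. Let $X$ be self-adjoint and affiliated with $\NN$. Suppose that $K_0+X$ and $K_0+X-JXJ$ are essentially self-adjoint on the intersections of the domains, and that $\Psi^{\rm fr}\in D(e^{-\beta X/2})$. Then $e^{-\beta(K_0+X)/2}\Psi^{\rm fr}$ is well defined, cyclic and separating. It lies in the natural cone, and after normalization it defines a $\beta$-KMS state for the dynamics generated by $K_0+X$.

The hypotheses hold for $X=\lambda\phi(v^x)$, by Lemma \ref{dyn} and because $X$ is Gaussian in $\Psi^{\rm fr}$. Since $K_0+X=L-\frac12P^2$ and $P$ commutes with $\NN$ and $L$, the dynamics on $\NN$ is $\tau_t$. We denote the normalized vector by $\Psi$ and set
\[
\omega_\beta(A)=\la\Psi,A\Psi\ra\quad(A\in\NN),\qquad \Psi_t=e^{-itL}\Psi,\qquad \gamma_t=e^{itL_f}e^{-itL}.
\]
By Trotter's formula $\gamma_t\in\NN$. Since $\Psi$ is cyclic for $\NN'$,
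\begin{equation}\label{total}
\text{the vectors }B'e^{iy\cdot P}\Psi,\text{ with }B'\in\RR',\ y\in\R^3,\text{ are total in }\KK .
\end{equation}

\begin{lemma}\label{exchange}
For all $t$ we have $\Psi_t=Je^{-itL_f}\Psi_{-t}$.
\end{lemma}

\begin{proof}
The unitary $e^{-itL_f}$ normalizes $\NN$, commutes with $J$ and fixes $\Psi^{\rm fr}$. Hence it preserves the natural cone, as does $\gamma_tJ\gamma_tJ$. Their product $e^{-itL}J\gamma_tJ$ implements $\tau_{-t}$ on $\NN$. The state $\omega_\beta$ is invariant and has only one representative in the cone, so this product fixes $\Psi$. As $J\Psi=\Psi$, we get $J\gamma_t\Psi=\Psi_{-t}$, which is the claim.
\end{proof}

\section{Path Integral Representation}

In this section we express $\Psi$ by a Feynman--Kac formula and read off its regularity. Put $\ell=|k|\oplus-|k|$. For a continuous path $b$ and $0\le s\le\beta/2$, let
\[
\alpha_s=-\lambda\int_0^se^{-(s-r)\ell}\iota v^{b_r}dr,\qquad
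\Upsilon_s=\exp\Big(-\lambda\int_0^s\la\iota v^{b_r},\alpha_r\ra dr\Big)\,e^{a^*(\alpha_s)}\Omega .
\]
Since $e^{\beta|k|/2}\sqrt n=\sqrt{1+n}$, all the norms $\|\la k\ra^m\alpha_s\|$ are bounded uniformly in $b$ and $s$. Differentiation gives $\partial_s\Upsilon_s=-(L_f+\lambda\phi(v^{b_s}))\Upsilon_s$.

\begin{proposition}\label{FK}
For Brownian motion $b$ we have
\begin{equation}\label{FKf}
\Psi(x)=c\,e^{-x^2/\beta}\,\E\big[\Upsilon_{\beta/2}\,\big|\,b_0=0,\ b_{\beta/2}=x\big].
\end{equation}
Moreover $\Psi\in\DD$, $|x|\Psi\in\KK$ and $\la\Psi,p\Psi\ra=0$. The law of $p$ in $\omega_\beta$ has a density proportional to $Z_\beta$.
\end{proposition}

\begin{proof}
Start $b$ with the Gaussian density $\psi$ of variance one, and define $X_s\in\KK$ by $\la\Xi,X_s\ra=\E\la\Xi(b_s),\Upsilon_s\ra$. It\^o's formula gives $\partial_s\la\Xi,X_s\ra=-\la L\Xi,X_s\ra$ for $\Xi\in\DD$, and hence for $\Xi\in D(L)$. Testing with $e^{(s-\beta/2)L}\Xi$, where $\Xi$ has compact spectral support, we find $X_{\beta/2}=e^{-\beta L/2}(\psi\otimes\Omega)$.

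By the definition of $\Psi$, this vector is a multiple of $e^{-P^2/2}\Psi$. By translation covariance it is also a multiple of $e^{-P^2/2}$ applied to the right side of \eqref{FKf}. This proves \eqref{FKf}.

Write the bridge as $b_r=b^0_r+2rx/\beta$, where $b^0$ is a bridge from $0$ to $0$. A derivative in $x$ then only produces a factor $k$ in the form factor. The bounds on $\alpha_s$ give $\Psi\in\DD$ and $|x|\Psi\in\KK$. By \eqref{FKf}, $\Psi$ is invariant under $(x,k)\mapsto(-x,-k)$, so $\la\Psi,p\Psi\ra=0$.

By \eqref{J} and $J\Psi=\Psi$, the operators $p$ and $P$ have the same law in $\Psi$. The component of $\Psi$ in the fiber with total momentum $P$ is $c\,\E[e^{-i(P-P_f)\cdot b_{\beta/2}}\Upsilon_{\beta/2}]$. Express its squared norm with two independent paths, and join the first to the reversal of the second. This gives a Brownian motion on $[0,\beta]$. Since $\la\iota v^y,e^{-s\ell}\iota v^{y'}\ra=C_\beta(y-y',s)$ for $0\le s\le\beta$, the result is $c^2Z_\beta(P)$.
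\end{proof}

\section{The Light Cone Estimate}\label{cone}

In this section we bound the time which the particle spends near the light cone. We use the weight
\[
w(x,t)=\frac{|t|}{4\pi}\int_{S^2}\la x+te\ra^{-4}de=\frac{|t|}{\la|x|-t\ra^2\la|x|+t\ra^2}.
\]
It satisfies $w(x-y,t)\le C\la y\ra^4w(x,t)$. By Kirchhoff's formula, a solution of the wave equation with Schwartz data is bounded by $Cw$ for $|t|\ge1$.

\begin{proposition}\label{lightcone}
$\displaystyle\int_\R\big(\|w^{1/2}\Psi_t\|^2+\|w^{1/2}p\Psi_t\|^2\big)\,dt<\infty$.
\end{proposition}

\subsection{Reduction to a Bound on the Field}

Fix a real radial $\zeta\ne0$ with $\widehat\zeta\in C_c^\infty$, and let $\chi=\zeta^2*\la\cdot\ra^{-4}$. Then $\chi$ is comparable to $\la x\ra^{-4}$. Its Fourier transform $c\,\widehat{\zeta^2}\,e^{-|k|}$ has compact support. Let $\Lambda$ be the wave with $\Lambda(\cdot,0)=0$ and $\partial_t\Lambda(\cdot,0)=\chi$. Kirchhoff's formula gives
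\begin{equation}\label{positive}
c\,w\le\mathrm{sgn}(t)\,\Lambda\le C\,w .
\end{equation}
By \eqref{wave}, $\Lambda=F_h$ for a real, radial, compactly supported $h\in\hh$, namely a multiple of $\widehat\chi/(|k|v)$. The key estimate is the following.

\begin{proposition}\label{key}
Let $g=h$ or $g=k^2h$. For both signs and all $m\in\{1,2,4,\dots\}$,
\[
\sum_{j=0}^{m-1}\|\phi'(g^x)\Psi_{\pm j}\|^2\le Cm .
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{lightcone}]
Lemma \ref{exchange} and \eqref{J} give
\begin{equation}\label{swap}
\|\phi(g_t)\Psi_t\|=\|\phi'(g^x)\Psi_{-t}\|,\qquad \|w^{1/2}p\Psi_t\|=\|w^{1/2}P\Psi_{-t}\| .
\end{equation}
By Proposition \ref{key}, $\|\phi(h_t)\Psi_t\|+\|\phi(k^2h_t)\Psi_t\|$ is therefore bounded along a sequence $t\to+\infty$, and along a sequence $t\to-\infty$.

For $\Xi\in\DD$ and $\Xi_t=e^{-itL}\Xi$, \eqref{heis} and \eqref{positive} imply
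\[
c\,\Big|\int_0^t\|w^{1/2}\Xi_s\|^2ds\Big|\le\la\Xi_t,\phi(h_t)\Xi_t\ra-\la\Xi,\phi(h)\Xi\ra .
\]
For $\Xi=\Psi$ the right side is bounded along these sequences. For $\Xi=P_i\Psi$ we use that $P$ commutes with $L$ and that $\sum_i[P_i,[P_i,\phi(f)]]=\phi(k^2f)$. Thus
\[
\sum_i\la P_i\Psi_t,\phi(h_t)P_i\Psi_t\ra=\mathrm{Re}\la P^2\Psi_t,\phi(h_t)\Psi_t\ra-\tfrac12\la\Psi_t,\phi(k^2h_t)\Psi_t\ra,
\]
which is again bounded along the sequences. The second identity in \eqref{swap} finishes the proof.
\end{proof}

\subsection{Proof of the Key Estimate}

In Proposition \ref{key} a freely evolving field is evaluated at the position of the particle, with which it is correlated. A union bound over all positions would lose a factor $\log m$. The next lemma shows that a path of bounded mean speed cannot gain this factor.

\begin{lemma}\label{greedy}
Let $\xi(y,j)$, $(y,j)\in\R^3\times\mathbb Z$, be a stationary centered Gaussian field which is continuous in $y$ and satisfies
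\begin{equation}\label{cov}
\sup_y|\E\,\xi(y,j)\xi(0,0)|\le C/(1+|j|).
\end{equation}
For $A>0$ put
\[
Y_m^A(y,i)=\sup\sum_{j=i}^{i+m-1}\Big(\min\{\xi(y_j,j)^2,A\}-|y_j-y_{j-1}|\Big),
\]
where the supremum is over all paths $(y_j)$ with $y_{i-1}=y$. Let $A_m=m^{1/4}$. Then $\|Y_m^{A_m}(0,0)\|_{L^2}\le Cm$ for $m\in\{1,2,4,\dots\}$.
\end{lemma}

\begin{proof}
We have $0\le Y^A_m\le mA$, and only paths of length at most $mA$ matter. The function $Y_m^A$ is $1$-Lipschitz in $y$, and its law does not depend on $(y,i)$.

By \eqref{cov}, for every path and every choice of signs, the sum of the $m$ terms $\pm\xi(y_j,j)$ has variance at most $Cm\log(2m)$. The function $\min\{r^2,A\}$ is $2\sqrt A$-Lipschitz. Hence $Y^{A_m}_m(y,i)$ is Lipschitz for the Cameron--Martin norm, with constant
\[
\sigma_m=C\big(A_m\,m\log(2m)\big)^{1/2}.
\]
By Gaussian concentration \cite{Le} it deviates from its mean $a_m$ by more than $r$ with probability at most $2e^{-r^2/2\sigma_m^2}$.

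The paths relevant for $Y_{2m}^{A_{2m}}(0,0)$ stay in the ball of radius $R=2mA_{2m}$. The supremum of $|\xi(\cdot,j)|$ over a unit cube has Gaussian tails. So, outside an event of probability $CmR^3e^{-cA_m}$, we have $\xi^2\le A_m$ on this ball at the times $0,\dots,2m-1$. In that case, cutting the paths in the middle gives
\[
Y_{2m}^{A_{2m}}(0,0)\le Y_m^{A_m}(0,0)+\sup_{|y|\le R}Y_m^{A_m}(y,m).
\]
A union bound over a net of spacing one shows that the last supremum has mean at most $a_m+C+C\sigma_m\sqrt{\log(2m)}$. The exceptional event contributes a bounded amount. Therefore $a_{2m}\le2a_m+Cm^{3/4}$, which gives $a_m\le Cm$. Since $\sigma_m\le Cm$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We treat the sign $+$; the other sign is identical. We have $\|\phi'(g^x)\Psi_j\|=\|\phi'(g^x_{-j})\gamma_j\Psi\|$.

The fields $\phi'(f)$ commute with $\gamma_t$, but not with each other. We therefore adjoin a Fock space over $L^2(\R^3)$, with vacuum $\Omega''$ and fields $\phi''(f)=a^*(f)+a(f)$. The commutators of the $\phi''$ are opposite to those of the $\phi'$. So the operators
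\[
\xi(y,j)=\phi'(g^y_{-j})+\phi''(g^y_{-j})
\]
commute with each other and with $\gamma_t$. Choose a Schr\"odinger representation $L^2(Q,\mathbb P)$ of the product Fock space in which they are multiplication operators. Under $\mathbb P$ they form a stationary Gaussian field, smooth in $y$, with covariance
\[
\E\,\xi(y,j)\xi(0,0)=\int_0^\infty a(\kappa)\frac{\sin\kappa|y|}{\kappa|y|}\cos(j\kappa)\,d\kappa,\qquad a=8\pi\kappa^2(1+n)g^2 .
\]
The function $a$ is smooth on $[0,\infty)$ and has compact support. The integral is $O(1/|y|)$, because the Dirichlet integrals $\int a(\kappa)\kappa^{-1}\sin(\kappa r)\,d\kappa$ are bounded in $r$. For $|y|\le|j|/2$ it is $O(1/|j|)$, as one sees by writing $\frac{\sin r}{r}=\frac12\int_{-1}^1e^{irs}ds$ and integrating by parts in $\kappa$. Thus \eqref{cov} holds.

Let $\Xi_t=\gamma_t\Psi\otimes\Omega''\in L^2(\R^3\times Q)$, and let $\E_t$ be the expectation for the probability measure $|\Xi_t|^2dx\,d\mathbb P$. Since $\phi''$ has mean zero in $\Omega''$,
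\begin{equation}\label{classical}
\|\phi'(g^x)\Psi_j\|^2\le\E_j\,\xi(x,j)^2 .
\end{equation}
We need two properties of these measures.

First, the law of $\xi$ does not depend on $t$. By Nelson's hypercontractive estimate \cite{Si}, which extends to Hilbert space valued functions since $e^{-sN}$ preserves positivity, the norm of $\Xi_0$ in $L^4(Q;L^2(\R^3))$ is at most $\|3^{N/2}\Psi\|$. Hence every function $X\ge0$ of $\xi$ satisfies
\begin{equation}\label{hyper}
\E_tX\le C\|X\|_{L^2(\mathbb P)} .
\end{equation}

Second, let $\mathcal V(y)$ be a bounded function of $y$ and $\xi$ which is $1$-Lipschitz in $y$. Then
\begin{equation}\label{ehrenfest}
|\E_t\mathcal V(x)-\E_s\mathcal V(x)|\le|t-s|\,\|p\Psi\| .
\end{equation}
By approximation we may assume that $\mathcal V=\sum_iX_i\,\mathcal V_i(y)$, where the $X_i$ are indicator functions of disjoint events for $\xi$, and the $\mathcal V_i$ are smooth with bounded derivatives and $|\nabla\mathcal V_i|\le1$. The $X_i$ commute with $\gamma_t$, $x$ and $p$. So Ehrenfest's identity gives
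\[
\frac d{dt}\E_t\mathcal V(x)=\mathrm{Re}\la(\nabla\mathcal V)(x)\,\Xi_t,p\,\Xi_t\ra .
\]
By stationarity $\|p\,\Xi_t\|=\|p\Psi\|$, and \eqref{ehrenfest} follows. In particular $\E_j|x|\le C(1+j)$.

Now put $A=A_m$ and $\mathcal V_j(y)=Y^A_{m-j}(y,j)$ for $0\le j\le m$, with $\mathcal V_m=0$. Choosing $y_j=y$ in the supremum, we see that
\[
\min\{\xi(y,j)^2,A\}\le\mathcal V_j(y)-\mathcal V_{j+1}(y).
\]
Apply $\E_j$, use \eqref{ehrenfest} to replace $\E_j\mathcal V_{j+1}$ by $\E_{j+1}\mathcal V_{j+1}$, and sum over $j$. This gives
\[
\sum_{j<m}\E_j\min\{\xi(x,j)^2,A\}\le\E_0\mathcal V_0(0)+\E_0|x|+m\|p\Psi\|\le Cm,
\]
by \eqref{hyper} and Lemma \ref{greedy}.

It remains to remove the truncation. The random variables $M_j=\sup_y\xi(y,j)^4(1+|y|)^{-1/4}$ are identically distributed under $\mathbb P$ and have all moments. By \eqref{hyper} and the Cauchy--Schwarz inequality, $\E_j\xi(x,j)^4\le C(1+j)^{1/4}\le CA$ for $j<m$. Since $\xi^2\le\min\{\xi^2,A\}+\xi^4/A$, the proposition follows from \eqref{classical}.
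\end{proof}

\section{Asymptotic Fields}\label{asymptotic}

In this section we prove Theorem \ref{gen}. Subsection \ref{tails} shows that the effect of a wave at large times is small, uniformly in its frequency. Subsection \ref{fast} computes its effect at bounded times. The two are combined in Subsection \ref{generation}.

\subsection{Large Times}\label{tails}

We allow random potentials, and $\E$ now denotes the average over their randomness.

\begin{lemma}\label{tail}
Let $\Xi\in\KK$, $M<\infty$ and $\epsilon>0$. The following holds for all sufficiently large $T$. If $F$ and $G$ are random potentials with $|G|\le1/T$ and
\begin{equation}\label{tailhyp}
\E\Big[|\partial_tG|^2+|\nabla G|^2+|\tfrac12\Delta G-F-FG|^2\Big]\le Mw^2\qquad\text{for }|t|\ge1,
\end{equation}
then $\E\|(S_F(t,s)-1)\Xi\|\le\epsilon$ whenever $s,t\ge T$ or $s,t\le-T$.
\end{lemma}

\begin{proof}
The operators $S_F(t,s)$ are unitary and commute with $\RR'$. By \eqref{total} we may assume that $\Xi=e^{iy\cdot P}\Psi$. Then Proposition \ref{lightcone} holds also for $\Xi_t=e^{-itL}\Xi$. We consider $T\le s\le t$; the other cases are the same.

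Let $\theta_0\in C_c^\infty(\R;[0,1])$ be equal to one near zero. Put $\theta(r)=\theta_0(r/R)$, $\theta_t=\theta(\phi(h_t))$ and $\theta'_t=\theta'(\phi(h_t))$. By \eqref{heis} and \eqref{positive}, the derivative of $\|(1-\theta_t)\Xi_t\|^2$ is bounded by $CR^{-1}\|w^{1/2}\Xi_t\|^2$, which is integrable. So we can fix $R$ such that
\begin{equation}\label{tight}
\sup_t\|(1-\theta_t)\Xi_t\|\le\epsilon/4 .
\end{equation}

Let $\Phi$ be a unit vector and $\Phi_r=U_F(r,t)\Phi$. Apply \eqref{heis} with a bounded function $\Theta$ such that $\Theta'=\theta^2+(\theta')^2$. By \eqref{positive},
\begin{equation}\label{smooth}
\int_0^\infty\big(\|w^{1/2}\theta_r\Phi_r\|^2+\|w^{1/2}\theta'_r\Phi_r\|^2\big)dr\le C_R ,
\end{equation}
where the constant does not depend on $F$. Next,
\[
\mathcal E_r:=(i\partial_r-L-F)(1+G)\Xi_r=\big(i\partial_tG+i\nabla G\cdot p+\tfrac12\Delta G-F-FG\big)\Xi_r ,
\]
and \eqref{heis} gives
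\[
\frac d{dr}\la\Phi_r,\theta_r(1+G)\Xi_r\ra=\la\theta_r'\Phi_r,\Lambda(1+G)\Xi_r\ra-i\la\theta_r\Phi_r,\mathcal E_r\ra .
\]
Integrate from $s$ to $t$, use \eqref{smooth}, and take the supremum over $\Phi$. With \eqref{tight} we obtain
\[
\|U_F(t,s)\Xi_s-\Xi_t\|\le\frac\epsilon2+\frac2T+C_R\Big(\int_T^\infty\big(\|w^{1/2}\Xi_r\|^2+\|w^{-1/2}\mathcal E_r\|^2\big)dr\Big)^{1/2}.
\]
The left side equals $\|(S_F(t,s)-1)\Xi\|$. By \eqref{tailhyp},
\[
\E\|w^{-1/2}\mathcal E_r\|^2\le3M\big(\|w^{1/2}\Xi_r\|^2+\|w^{1/2}p\,\Xi_r\|^2\big).
\]
The lemma now follows from Proposition \ref{lightcone}.
\end{proof}

For $f\in C_c^\infty(\R^3\setminus\{0\})$ the wave $F_f$ has Schwartz data, so the lemma applies with $F=F_f$ and $G=0$. By \eqref{SW}, $W_t(f)$ converges strongly as $t\to\pm\infty$. So does its adjoint $W_t(-f)$, and the limits are unitary. This proves the first part of Theorem \ref{gen}. It also shows that
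\begin{equation}\label{SinA}
S_{F_f}=W_+(f)^*W_-(f)\in\Aa .
\end{equation}

\subsection{Rapidly Oscillating Potentials}\label{fast}

\begin{lemma}\label{homog}
Let $\nu\in\R$ and $e_1,\dots,e_l\in S^2$, with $e_i\ne\pm e_j$ for $i\ne j$. Let $u_{j,K}$ be complex functions which, on $\R^3\times[-T,T]$, are bounded together with each derivative uniformly in $K$. Suppose that $-\frac14\sum_j|u_{j,K}|^2$ converges there uniformly to a potential $V$ as $K\to\infty$. Put
\[
G=K^{-1}\mathrm{Re}\sum_ju_{j,K}\,e^{iK(e_j\cdot x-\nu t)},\qquad F=\tfrac12\Delta G .
\]
Then $S_F(T,-T)\to S_V(T,-T)$ strongly as $K\to\infty$.
\end{lemma}

\begin{proof}
Let $\Xi\in\DD$ and $\Xi_t=U_V(t,-T)\Xi$. Then
\[
(i\partial_t-L-F)(1+G)\Xi_t=\big(i\partial_tG+i\nabla G\cdot p-FG+V+VG\big)\Xi_t .
\]
The non-oscillating part of $FG$ is $V+o(1)$. So, up to an error which is $o(1)$ in norm, the right side is a finite sum of terms $e^{iK(d\cdot x-\nu't)}X(t)$ with $d\neq0$. The vectors $X(t)$ and $\partial_tX(t)$ are bounded in $\DD$ uniformly in $K$.

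For each such term, add $2K^{-2}|d|^{-2}e^{iK(d\cdot x-\nu't)}X(t)$ to $(1+G)\Xi_t$. Since $F=O(K)$, this cancels the term up to $O(1/K)$. The resulting vector is $\Xi_t+O(1/K)$, and it solves the Schr\"odinger equation for $L+F$ up to $o(1)$. Duhamel's formula gives $U_F(T,-T)\Xi\to\Xi_T$.
\end{proof}

We shall apply this to superpositions of narrow beams. Let $u$ be real and radial with $\widehat u\in C_c^\infty(\R^3)$. With $|D|=\sqrt{-\Delta}$, put
\[
B_e(\cdot,t)=e^{-it|D|}\big(e^{iKe\cdot x}u\big),\qquad e\in S^2 .
\]
A single beam does not decay before time $K$. On average over its direction, however, it does.

\begin{lemma}\label{beam}
For large $K$ and $|t|\ge1$, with $C$ independent of $K$,
\[
\int_{S^2}\Big(|B_e|^2+K^{-2}|\partial_tB_e|^2+K^{-2}|\nabla B_e|^2+K^{-4}|\Delta B_e|^2\Big)de\le Cw^2 .
\]
\end{lemma}

\begin{proof}
By rotation covariance, the left side is $4\pi$ times the mean of the integrand, for fixed $e$, over the sphere of radius $|x|$. The integrand is a sum of terms $|B|^2$ with $B=e^{-it|D|}(e^{iKe\cdot x}\tilde u)$. Here $\tilde u$ stays in a bounded set of Schwartz space, and its Fourier transform is supported in a fixed ball.

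Such a function $B$ is the time derivative of the wave $i|D|^{-1}B$. At $t=0$ this wave and its first derivatives are $O(\la x\ra^{-r})$ for every $r$, uniformly in $K$. Split its Cauchy data by a smooth partition of unity at unit scale. By Huygens' principle, the piece near $z$ gives a solution supported in $||x-z|-|t||\le C$. By conservation of energy, the time derivative of this solution has $L^2$ norm $O(\la z\ra^{-r})$. Hence, for every $r$,
\[
\big\|\la|x|-|t|\ra^rB(\cdot,t)\big\|_{L^2}\le C_r .
\]

The Fourier transform of $B(\cdot,t)$ is supported in a ball of fixed radius. Therefore $|B|^2\le C_r|B|^2*\la\cdot\ra^{-r-4}$. The mean of $\la x-x'\ra^{-r-4}$ over the sphere of radius $|x|$ is at most $\la x\ra^{-2}\la|x|-|x'|\ra^{-r}$. So the spherical mean of $|B|^2$ is at most $C_r\la x\ra^{-2}\la|x|-|t|\ra^{-r}$. For $r=10$ this is at most $Cw^2$.
\end{proof}

\subsection{Proof That $\Aa=\MM$}\label{generation}

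If $V$ is a potential with $\int\sup_x|V|\,dt<\infty$, then $S_V$ is given by a norm convergent Dyson series. We use the following criterion for $S_V\in\Aa$.

\begin{lemma}\label{criterion}
Let $V$ be as above, and let $G_l$ and $F_l=\frac12\Delta G_l$ be random potentials. Suppose that
\begin{itemize}
\item[(i)] $S_{F_l}$ exists and belongs to $\Aa$;
\item[(ii)] $G_l\to0$ uniformly in all variables, and \eqref{tailhyp} holds with $M$ independent of $l$;
\item[(iii)] $\E\|(S_{F_l}(T,-T)-S_V(T,-T))\Xi\|\to0$ for all $T\in\mathbb N$ and $\Xi\in\KK$.
\end{itemize}
Then $S_V\in\Aa$.
\end{lemma}

\begin{proof}
For $t\ge T$ and $F=F_l$, unitarity gives
\begin{align*}
\|(S_F(t,-t)-S_V)\Xi\|\le{}&\|(S_F(-T,-t)-1)\Xi\|+\|(S_F(T,-T)-S_V(T,-T))\Xi\|\\
&+\|(S_V(T,-T)-S_V)\Xi\|+\|(S_F(t,T)-1)S_V\Xi\| .
\end{align*}
Take expectations and let first $t$, then $l$ and then $T$ tend to infinity. By Lemma \ref{tail}, $\E\|(S_{F_l}-S_V)\Xi\|\to0$ for every $\Xi$. So $S_V$ commutes with $\Aa'$.
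\end{proof}

\medskip\noindent
{\bf Step 1: potentials carried by light rays.}
Let $u$ be as in Lemma \ref{beam}. Let $\pi$ be a continuous function on $\R^3\times S^2$ with $0<\pi(y,e)\le C\la y\ra^{-12}$, and let $\mu$ be its integral. Put
\begin{equation}\label{rays}
V(x,t)=-\frac14\int\pi(y,e)\,u(x-y-te)^2\,dy\,de .
\end{equation}
This is a potential with $|V|\le C\la t\ra^{-2}$. We claim that $S_V\in\Aa$.

Let $(y_j,e_j)$ be independent with density $\pi/\mu$, and let $\sigma_j$ be independent symmetric signs. Define
\[
G=\frac1K\sqrt{\frac\mu l}\,\sum_{j=1}^l\sigma_j\,\mathrm{Re}\,B_{e_j}(x-y_j,t),\qquad F=\tfrac12\Delta G .
\]
Since $\lambda\neq0$ and $\widehat\rho>0$, for large $K$ the wave $F$ is of the form $F_f$ with $f\in C_c^\infty(\R^3\setminus\{0\})$. So (i) holds by \eqref{SinA}.

For (ii), note that $|G|\le C\sqrt l/K$. By Lemma \ref{beam},
\[
\E\big[|\partial_tG|^2+|\nabla G|^2\big]\le C\int\la y\ra^{-12}w(x-y,t)^2dy\le Cw^2 .
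\]
The functions $B_e$ and $K^{-2}\Delta B_e$ are uniformly bounded, so their fourth powers are dominated by their squares. Khintchine's inequality then gives, in the same way, $\E|KG|^4+\E|K^{-1}F|^4\le Cw^2$. Hence $\E|FG|^2\le Cw^2$. All constants are independent of $l$ and $K$.

For (iii), write $B_e=u_{e,K}\,e^{iK(e\cdot x-t)}$. The spatial Fourier transform of $u_{e,K}$ is $e^{-it(|Ke+q|-K)}\widehat u(q)$. So, for bounded times, $u_{e,K}$ has uniformly bounded derivatives and converges uniformly to $u(x-te)$. For fixed $l$, Lemma \ref{homog} applies almost surely, with the limit
\[
V_l=-\frac\mu{4l}\sum_{j=1}^lu(x-y_j-te_j)^2 .
\]
We have $\E V_l=V$ and $\sup_{x,t}\E|V_l-V|^2\le C/l$. By Duhamel's formula,
\[
\E\|(S_{V_l}(T,-T)-S_V(T,-T))\Xi\|\le CT\,l^{-1/2}\|\Xi\| .
\]
Since $\KK$ is separable, we can choose $K=K_l$ growing so fast that (ii) and (iii) hold. The claim follows from Lemma \ref{criterion}.

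\medskip\noindent
{\bf Step 2: potentials with spacelike frequencies.}
Let $V=\int\widehat V(k,\nu)e^{i(k\cdot x-\nu t)}dk\,d\nu$ be real, with $\widehat V\in C_c^\infty(\{|\nu|<|k|\})$. We claim that $S_V\in\Aa$.

For any function $g$ we have $\int_{S^2}g(k\cdot e)\,de=\frac{2\pi}{|k|}\int_{-|k|}^{|k|}g(\nu)\,d\nu$. Therefore
\[
V(x,t)=\int_{S^2}V_e(x-te)\,de,\qquad V_e(x)=\int\frac{|k|}{2\pi}\widehat V(k,k\cdot e)\,e^{ik\cdot x}dk .
\]
Choose $u$ such that $\widehat{u^2}>0$ on a closed ball containing all the frequencies $k$ which occur. Dividing by $\widehat{u^2}$, we can write $V$ in the form \eqref{rays} with a real function $\pi$ which is Schwartz in $y$, uniformly in $e$. Such a function is a difference of two positive functions as in Step 1. So $V=V_1-V_2$, with $V_1$ and $V_2$ as in Step 1.

The operator $S_{z_1V_1+z_2V_2}$, defined by its Dyson series, is an entire function of $(z_1,z_2)$. It belongs to $\Aa$ for $z_1,z_2>0$, and hence for all $(z_1,z_2)$. This proves the claim.

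\medskip\noindent
{\bf Step 3: functions of the position.}
Now let $u(x,t)$ be real with $\widehat u\in C_c^\infty(\R^4)$. Put $G=K^{-1}u\cos(Kx_1)$ and $F=\frac12\Delta G$. For large $K$ the potential $F$ is as in Step 2. Since $u$ is a Schwartz function, \eqref{tailhyp} holds uniformly in $K$. Lemmas \ref{homog} and \ref{criterion} give $S_{-u^2/4}\in\Aa$.

Replacing $u$ by $\sqrt zu$ and differentiating at $z=0$, we get $\int\tau_t(u(x,t)^2)\,dt\in\Aa$. By polarization the same holds with a product $u_1u_2$ in place of $u^2$. Let $u_2$ tend to $1$ boundedly and locally uniformly. Then take $u_1=g(x)\delta(t)$, where $\delta$ runs through an approximate identity at a time $s$. We find $\tau_s(g(x))\in\Aa$ for all $s$ and all real $g$ with $\widehat g\in C_c^\infty$. The same then holds for all bounded Borel functions $g$.

\medskip\noindent
{\bf Step 4: the field and the momentum.}
By Step 3 and the Dyson series, $S_V(t,s)\in\Aa$ for every potential $V$. By \eqref{SW}, $W(f)=W_+(f)\lim_{t\to\infty}S_{F_f}(t,0)$. So $W(f)\in\Aa$ for $f\in C_c^\infty(\R^3\setminus\{0\})$, and therefore $\RR\subset\Aa$.

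Let $Q\in\Aa'$. It commutes with $\tau_t(e^{iq\cdot x})e^{-iq\cdot x}$, whose derivative at $t=0$ is $i(q\cdot p-q^2/2)$ on $\DD$. Hence
\[
\la q\cdot p\,\Xi',Q\,\Xi\ra=\la\Xi',Q\,q\cdot p\,\Xi\ra\qquad(\Xi,\Xi'\in\DD).
\]
Since $\DD$ is a core for $q\cdot p$, the operator $Q$ commutes with $p$. Thus $\Aa$ contains $\RR$ and all bounded functions of $x$ and of $p$. This gives $\Aa=\MM$ and completes the proof of Theorem \ref{gen}. \qed

\section{Return to Equilibrium}

In this section we deduce the remaining parts of Theorem \ref{main}. Fix $q\in\R^3$. The space $\NN_q\Psi$ is dense in $\KK$, and $A\in\NN_q$ is determined by $A\Psi$. Since $A^*A\in\NN$, the formula
\[
\mathcal U_q(t)A\Psi=\tau_t(A)\Psi\qquad(A\in\NN_q)
\]
defines a unitary group on $\KK$. By weak compactness, a bounded sequence $A_i\in\NN_q$ converges $\sigma$-weakly as soon as $A_i\Psi$ converges weakly.

\begin{proposition}\label{mixing}
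Let $A\in\NN_q$. As $t\to\pm\infty$, $\tau_t(A)$ converges $\sigma$-weakly to $\omega_\beta(A)1$ if $q=0$, and to $0$ if $q\ne0$.
\end{proposition}

\begin{proof}
Let $t_i\to+\infty$ be a sequence along which $\mathcal U_q(t_i)$ converges weakly, with limit $\Gamma$. Then $\mathcal U_q(-t_i)\to\Gamma^*$ weakly, and $\Gamma\Gamma^*=\Gamma^*\Gamma$. For $A\in\NN_q$ the limits
\[
\Pi_\pm(A)=\lim_i\tau_{\pm t_i}(A)\in\NN_q
\]
exist $\sigma$-weakly. They satisfy $\Pi_+(A)\Psi=\Gamma A\Psi$ and $\Pi_-(A)\Psi=\Gamma^*A\Psi$. In particular $\Pi_+\Pi_-=\Pi_-\Pi_+$.

We claim that $\Pi_\pm(A)$ commutes with all $W_\pm(f)$. Suppose first that $A=e^{iq\cdot x}e^{iy\cdot p}W(g^x)$. By the Weyl relations,
\[
\|[\tau_t(A),W_t(f)]\|=\|[A,W(f_t)]\|\le2\sup_x|\la g^x,f_t\ra| .
\]
The right side tends to zero by the decay of waves, first for $g\in C_c^\infty(\R^3\setminus\{0\})$ and then for all $g$ by density in $L^2$. Since $W_t(f)$ and its adjoint converge strongly, the claim holds for such $A$.

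By Lemma \ref{modular} and Kaplansky's theorem, a general $A\in\NN_q$ is the strong limit of a bounded sequence $A_r$ of linear combinations of these operators. The sequence $\Pi_\pm(A_r)$ is bounded, and $\Pi_\pm(A_r)\Psi\to\Pi_\pm(A)\Psi$. So it converges $\sigma$-weakly to $\Pi_\pm(A)$, and the claim follows.

The operator $\Pi_+\Pi_-(A)=\Pi_-\Pi_+(A)$ therefore commutes with all $W_+(f)$ and all $W_-(f)$. By Theorem \ref{gen} it lies in the center of $\MM$, so it is a scalar.

If $q\ne0$, the only scalar in $\NN_q$ is $0$. Then $\Gamma^*\Gamma=0$, so $\Gamma=0$. If $q=0$, the scalar is $\omega_\beta(A)$, and $\Gamma^*\Gamma$ is the projection onto $\Psi$. Since $\Gamma\Psi=\Psi$, the operator $\Gamma$ is this projection as well.

In both cases $\Gamma$ is self-adjoint and independent of the sequence. Hence $\mathcal U_q(t)\to\Gamma$ weakly as $t\to\pm\infty$, which proves the proposition.
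\end{proof}

\begin{proposition}\label{drude}
We have $\|x\Psi_t\|=o(|t|)$ as $t\to\pm\infty$. Consequently $\tau_t(1\{|x|\ge\epsilon|t|\})\to0$ strongly for every $\epsilon>0$.
\end{proposition}

\begin{proof}
Apply Ehrenfest's identity to $R\sin(x_i/R)$ and let $R\to\infty$. This gives
\[
e^{itL}x_i\Psi_t=x_i\Psi+\int_0^t\mathcal U_0(s)\,p_i\Psi\,ds .
\]
By Proposition \ref{mixing}, the only vectors invariant under $\mathcal U_0$ are the multiples of $\Psi$. By Proposition \ref{FK}, $p_i\Psi$ is orthogonal to them. The mean ergodic theorem gives the first assertion. The second then holds on the vectors \eqref{total} by Chebyshev's inequality, and hence on all of $\KK$.
\end{proof}

\section*{Appendix}

This appendix contains the two proofs which were postponed in Section \ref{standard}.

\begin{proof}[Proof of Lemma \ref{dyn}]
Each generator is the sum of a real function of $p$, $P_f$, $L_f$ and a perturbation $X$, which consists of field operators and possibly a potential. The unitary group of the first summand preserves every norm $\|\cdot\|_m$. The perturbation changes $N$ by at most one. Since $v$ decays rapidly, $\|X\Xi\|_m\le C_m\|(N+1)^{1/2}\Xi\|_m$. The $r$-th term of the Dyson series is therefore bounded in $\|\cdot\|_m$ by
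\[
\frac{(C_m|t-s|)^r}{r!}\,\|(N+r)^{r/2}\Xi\|_m\le\frac{(C_m'|t-s|)^r}{\sqrt{r!}}\,\|\Xi\|_{m+1}.
\]
So the series converges in $\DD$ and defines a unitary propagator with the stated properties. In the time independent case, $\DD$ is an invariant domain of the group and hence a core.

The same estimate shows that $W(f)$ preserves $\DD$ if $f\in\hh$ has compact support. To obtain \eqref{shift}, differentiate in $t$ on $\DD$ and use
\[
W(f_t)=e^{-itL_f}W(f)e^{itL_f},\qquad W(f_t)^*\lambda\phi(v^x)W(f_t)=\lambda\phi(v^x)+F_f(x,t).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{modular}]
Let $\NN^\circ$ be the von Neumann algebra generated by the $e^{iy\cdot p}$ and $W(f^x)$. The operators $A=W(f^x)e^{iy\cdot p}$ span a weakly dense $*$-subalgebra. By \eqref{J}, $J\NN^\circ J$ is generated by $\RR'$ and the $e^{iy\cdot P}$, so it commutes with $\NN^\circ$.

Apply $e^{ix\cdot P_f}$ and then the Fourier transform in $x$. This identifies $\KK$ with $L^2(\R^3,dP;\FF)$. Here $p$ becomes $P-P_f$, $W(f^x)$ becomes $W(f)$, and $\Psi^{\rm fr}$ becomes $g_\beta(P)\Omega$ with $g_\beta(P)=c\,e^{-\beta P^2/4}$. The conjugation $J$ maps $g(P)\varphi$ to $\bar g(P-P_f)J_f\varphi$, for $g\in L^2$ and $\varphi\in\FF$.

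The vectors $A\Psi^{\rm fr}=e^{iy\cdot P}g_\beta(P)W(f)\Omega$ are total. So $\Psi^{\rm fr}$ is cyclic for $\NN^\circ$, and it is separating because $J\Psi^{\rm fr}=\Psi^{\rm fr}$. The Araki--Woods identity $e^{-\beta L_f/2}W(f)\Omega=J_fW(-f)\Omega$ gives
\[
e^{-\beta K_0/2}A\Psi^{\rm fr}=e^{iy\cdot P}g_\beta(P-P_f)J_fW(-f)\Omega=JA^*\Psi^{\rm fr}.
\]
Thus the Tomita operator of $\Psi^{\rm fr}$ is a restriction of $Je^{-\beta K_0/2}$. The group $e^{itK_0}$ normalizes $\NN^\circ$ and fixes $\Psi^{\rm fr}$. So $\NN^\circ\Psi^{\rm fr}$ is invariant under this group, and is therefore a core for $e^{-\beta K_0/2}$. Hence the two operators coincide.

By Tomita's theorem, $\NN^\circ$ is the commutant of $J\NN^\circ J$. This is the commutant of $\RR'$ and the translations, which is $\NN$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AH} A. Abdesselam and D. Hasler, Analyticity of the ground state energy for massless Nelson models, Comm. Math. Phys. 310 (2012), 511--536.
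\bibitem{AS} A. Agrachev and A. Sarychev, Navier--Stokes equations: controllability by means of low modes forcing, J. Math. Fluid Mech. 7 (2005), 108--152.
\bibitem{AW} H. Araki and E. J. Woods, Representations of the canonical commutation relations describing a nonrelativistic infinite free Bose gas, J. Math. Phys. 4 (1963), 637--662.
\bibitem{Ba} M. Babillot, On the mixing property for hyperbolic systems, Israel J. Math. 129 (2002), 61--76.
\bibitem{BFS} V. Bach, J. Fr\"ohlich and I. M. Sigal, Return to equilibrium, J. Math. Phys. 41 (2000), 3985--4060.
\bibitem{Co} Y. Coud\`ene, On invariant distributions and mixing, Ergodic Theory Dynam. Systems 27 (2007), 109--112.
\bibitem{CGGK} J. T. Cox, A. Gandolfi, P. Griffin and H. Kesten, Greedy lattice animals I: upper bounds, Ann. Appl. Probab. 3 (1993), 1151--1169.
\bibitem{DF} W. De Roeck and J. Fr\"ohlich, Diffusion of a massive quantum particle coupled to a quasi-free thermal medium, Comm. Math. Phys. 303 (2011), 613--707.
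\bibitem{DFP} W. De Roeck, J. Fr\"ohlich and A. Pizzo, Quantum Brownian motion in a simple model system, Comm. Math. Phys. 293 (2010), 361--398.
\bibitem{DK} W. De Roeck and A. Kupiainen, Diffusion for a quantum particle coupled to phonons in $d\ge3$, Comm. Math. Phys. 323 (2013), 889--973.
\bibitem{DJ} J. Derezi\'nski and V. Jak\v si\'c, Return to equilibrium for Pauli--Fierz systems, Ann. Henri Poincar\'e 4 (2003), 739--793.
\bibitem{DJP} J. Derezi\'nski, V. Jak\v si\'c and C.-A. Pillet, Perturbation theory of $W^*$-dynamics, Liouvilleans and KMS-states, Rev. Math. Phys. 15 (2003), 447--489.
\bibitem{Er} L. Erd\H{o}s, Linear Boltzmann equation as the long time dynamics of an electron weakly coupled to a phonon field, J. Stat. Phys. 107 (2002), 1043--1127.
\bibitem{Fr} J. Fr\"ohlich, On the infrared problem in a model of scalar electrons and massless, scalar bosons, Ann. Inst. H. Poincar\'e A 19 (1973), 1--103.
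\bibitem{FM} J. Fr\"ohlich and M. Merkli, Another return of ``return to equilibrium'', Comm. Math. Phys. 251 (2004), 235--262.
\bibitem{HHS} D. Hasler, B. Hinrichs and O. Siebert, Non-Fock ground states in the translation-invariant Nelson model revisited non-perturbatively, arXiv:2302.06998.
\bibitem{JP1} V. Jak\v si\'c and C.-A. Pillet, On a model for quantum friction III: ergodic properties of the spin-boson system, Comm. Math. Phys. 178 (1996), 627--651.
\bibitem{JP2} V. Jak\v si\'c and C.-A. Pillet, Ergodic properties of classical dissipative systems I, Acta Math. 181 (1998), 245--282.
\bibitem{Ka} T. Kato, Wave operators and similarity for some non-selfadjoint operators, Math. Ann. 162 (1966), 258--279.
\bibitem{Le} M. Ledoux, The Concentration of Measure Phenomenon, American Mathematical Society, 2001.
\bibitem{NRT} H. Narnhofer, M. Requardt and W. Thirring, Quasiparticles at finite temperatures, Comm. Math. Phys. 92 (1983), 247--268.
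\bibitem{Ne} E. Nelson, Interaction of nonrelativistic particles with a quantized scalar field, J. Math. Phys. 5 (1964), 1190--1197.
\bibitem{Pi} A. Pizzo, Scattering of an infraparticle: the one particle sector in Nelson's massless model, Ann. Henri Poincar\'e 6 (2005), 553--606.
\bibitem{Si} B. Simon, The $P(\phi)_2$ Euclidean (Quantum) Field Theory, Princeton University Press, 1974.
\end{thebibliography}

\end{document}
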